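\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{algorithm}{section}

\newcommand{\svrp}{\ensuremath{\mathsf{StochVRP}}}
\newcommand{\OPT}{\mathsf{opt}}
\newcommand{\obj}{\mathsf{obj}}
\newcommand{\rec}{\mathsf{rec}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\rad}{\mathsf{rad}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\Ball}{\mathsf{Ball}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sse}{\subseteq}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Nearly Tight Bounds for Stochastic Vehicle Routing with Recourse}
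\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In two-stage stochastic vehicle routing (\svrp), a fixed route is chosen before the demands are known. Demands that it cannot carry are served by a recourse route, at $\lambda$ times the cost. G{\o}rtz, Nagarajan and Saket gave an $O(\log^2 n\cdot\log(n\lambda))$-approximation algorithm for arbitrary demand distributions, and ruled out constant ratios under the Unique Games Conjecture.

We give an $O(\log^{1+\eps}n)$-approximation algorithm for every fixed $\eps>0$, with no dependence on $\lambda$ in the ratio. The exponent is optimal: an $O(\log^{1-\eps}n)$-approximation would give randomized quasi-polynomial time algorithms for NP. The main tool is a tree of polynomial size that represents all tours of a general metric at a loss of only $O(\log^{\eps}n)$ in cost. It also yields a polynomial time $O(\log^{1+\eps}n\cdot\log k)$-approximation for group Steiner tree with $k$ groups in general graphs.
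\end{abstract}

\section{Introduction}

A supplier sends a vehicle of limited capacity along the same route every day, although the orders change from day to day. Once the day's orders are in, the supplier decides which of them to put on the regular route, and pays a premium for extra trips that deliver the rest. How should the regular route be chosen? G{\o}rtz, Nagarajan and Saket~\cite{GNS12} formalized this question as a two-stage stochastic problem. We recall their model and then state our results.

\medskip\noindent
{\bf Vehicle Routing Problem (VRP).} We are given an $n$-point metric $(V,d)$, a depot $r\in V$ and demands $q\in[0,1]^V$ with $q_r=0$. Demands are scaled so that the vehicle has capacity one. An \emph{$r$-tour} is a cycle through $r$. It can serve any set of its vertices whose total demand is at most one. The goal is a collection of $r$-tours of least total length such that every positive demand is served in full by one of them.

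\medskip\noindent
{\bf Two-stage Stochastic VRP (\svrp).} Now $q$ is drawn from a distribution $\D$, and there is an inflation factor $\lambda\ge1$.
\begin{itemize}
\item Before seeing $q$ we choose a \emph{fixed tour} $\tau$, which is a multiset of $r$-tours, and pay its length $d(\tau)$.
\item After seeing $q$ we assign some of the demands to the $r$-tours of $\tau$, respecting capacity. The remaining demands are served by a VRP solution, the \emph{recourse tour}, for which we pay $\lambda$ times its length.
\end{itemize}
Let $\rec(\tau,q)$ be the least possible second payment. Put $\obj(\tau)=d(\tau)+\Ex\,\rec(\tau,q)$ and $\OPT=\min_\tau\obj(\tau)$. An algorithm must output a fixed tour and a polynomial time rule for the second stage. The distribution is either an explicit list of scenarios or a black box that returns samples. In the black-box case, as in~\cite{GNS12}, ``polynomial time'' allows a polynomial dependence on $\lambda$.

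\medskip\noindent
{\bf Our Results, Techniques and Outline.} The main theorem of~\cite{GNS12} is an $O(\log^2n\cdot\log(n\lambda))$-approximation. We prove:

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a randomized polynomial time $O(\log^{1+\eps}n)$-approximation algorithm for \svrp{} under arbitrary distributions. If the running time may be larger by a factor $n^{O(\log n)}$, the ratio is $O(\log n)$.
\end{theorem}

The three logarithms in~\cite{GNS12} come from embedding the metric into a tree, rounding on that tree, and greedy set cover. We pay in full for only one of them.

In place of the tree embedding we use a \emph{route tree} (Section~\ref{sec:tree}), which records the ways of recursively cutting a tour into subpaths. The endpoints of a subpath are recorded only approximately. We cut at points where the metric is locally dense, and then the numbers of choices at successive levels telescope to a polynomial.

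In place of set cover we solve one linear program on route trees and sample $r$-tours from it (Section~\ref{sec:explicit}). The sample satisfies Hall's condition for \emph{every} demand vector that the fractional solution can serve. This is why neither $\lambda$ nor the number of scenarios appears in the ratio. The union bound needs only a small random subset of each Hall set, so its loss is added to the rounding loss instead of being multiplied by it. For this argument a sampled tour must not spend its probability on many copies of the same vertex. Section~\ref{sec:sample} gives a sampler with this property. Black-box distributions are treated in Section~\ref{sec:blackbox}.

Our second result, proved in Section~\ref{sec:hard}, is a nearly matching lower bound.

\begin{theorem}\label{thm:hard}
The following hold for \svrp{} on tree metrics, with demands in $\{0,1\}$, polynomially many explicit scenarios and $\lambda=O(\log n)$.
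\begin{enumerate}
\item[(i)] There is $c>0$ such that for every fixed integer $\lambda>1/c$ it is NP-hard to achieve ratio $c\lambda$.
\item[(ii)] For every $\eps>0$, no randomized quasi-polynomial time algorithm has ratio $O(\log^{1-\eps}n)$, unless $\mathrm{NP}\sse\mathrm{BPTIME}(2^{\mathrm{polylog}\,N})$.
\item[(iii)] No such algorithm has ratio $o(\log n/\log\log n)$, unless $\mathrm{NP}\sse\bigcap_{\delta>0}\mathrm{BPTIME}(2^{N^\delta})$.
\end{enumerate}
\end{theorem}

The previous lower bound was $\omega(1)$ under the Unique Games Conjecture, on the narrower class of star-like metrics~\cite{GNS12}. Part (i) is tight, because the empty fixed tour gives an $O(\lambda)$-approximation. Theorem~\ref{thm:main} and part (ii) determine the exponent of $\log n$. We do not determine the exact order: a factor $\log^\eps n$ remains in polynomial time, and a factor $\log\log n$ in quasi-polynomial time.

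Finally, Section~\ref{sec:gst} applies route trees to a classical problem.

\begin{theorem}\label{thm:gst}
For every fixed $\eps>0$ there is a randomized polynomial time $O(\log^{1+\eps}n\cdot\log k)$-approximation algorithm for group Steiner tree with $k\ge2$ groups in undirected edge-weighted graphs.
\end{theorem}

The best earlier polynomial time ratio that we know of is $O(\log^2n\cdot\log k)$~\cite{GKR00,FRT04}. When $k$ and $n$ are polynomially related, Theorem~\ref{thm:gst} matches the exponent in the $\log^{2-\eps}k$ hardness of Halperin and Krauthgamer~\cite{HK03}.

\medskip\noindent
{\bf Related Work.} We know of no earlier improvement to the bounds of~\cite{GNS12}. That paper also gives a quasi-polynomial time $O(\log n\cdot\log(nm))$-approximation for $m$ scenarios. For independent demands it gives ratio $O(\log(n\lambda)/\log\log(n\lambda))$ and asks for a constant; we do not address that question. Constant ratios are known in the different \emph{a priori} model, where the vehicle refills during its tour~\cite{GNR12,ZX26}.

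Recursion on subpaths with guessed endpoints is the idea behind the quasi-polynomial time algorithm of Chekuri and P\'al~\cite{CP05} for submodular orienteering. The work closest to our route trees is that of Rohwedder and Zenklusen~\cite{RZ26}. They cut a path into many pieces, remember the endpoints of one piece at a time, and lose an additive term per level equal to the number of pieces. We use this idea. In directed graphs it gives ratio $O(n^\eps)$ in polynomial time, which Rohwedder~\cite{R26} has improved to $2^{O(\sqrt{\log n\log\log n})}$. We can round endpoints to portals, in the spirit of Arora~\cite{A98}, because our metric is undirected and we have no hard length budget. Trees that contain many copies of each vertex were used for group Steiner tree by Bartal and Mendel~\cite{BM04}, and telescoping ratios of ball sizes are familiar from~\cite{FRT04}. Our distinction between forward and trapped subpaths adapts the decomposition of Blum et al.~\cite{BCK07} for orienteering.

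The sampler builds on the rounding of Garg, Konjevod and Ravi~\cite{GKR00}, with capacity constraints in every subtree as in~\cite{KRS02,GNS12}. Connecting vertices of large fractional value outright is an idea used for covering Steiner tree in~\cite{GS06}. The subsampling of Hall sets is an instance of Maurey's empirical method. The lower bound combines the colorable hypergraphs used in~\cite{GNS12} with the recursive composition and random subtrees of~\cite{HKKSW07,HK03}. The choice of depth in part (iii) follows~\cite{GLL19}.

\section{Algorithm for Explicit Scenarios}\label{sec:explicit}

In this section $\D$ consists of scenarios $q^1,\dots,q^m$ with probabilities $\nu_1,\dots,\nu_m$. Throughout the paper $n\ge2$, $\log$ has base two, and $\partial U$ is the set of edges with exactly one end in $U$. We use four known facts.
\begin{enumerate}
\item[(F1)] If $y\ge0$ satisfies $y(\partial U)\ge1$ for every $U$ that separates a terminal set, then a minimum spanning tree of the terminals in the shortest-path metric has length at most $2\sum_ed_ey_e$~\cite{GB93}.
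\item[(F2)] The demands of a set $S$ have a VRP solution of length $O(\mathsf{MST}(S\cup\{r\})+\sum_{v\in S}q_vd(r,v))$, and it can be found in polynomial time~\cite{HR85,AG87}.
\item[(F3)] Suppose demands can be split among the $r$-tours that visit them, with load at most one per $r$-tour. Then in polynomial time they can be assigned unsplit so that each $r$-tour receives load at most one plus one further demand~\cite{LST90}. Hence two copies of each $r$-tour serve them all.
\item[(F4)] Some optimal fixed tour has at most $n$ $r$-tours~\cite[Section 3.1]{GNS12}.
\end{enumerate}

\noindent
{\bf Route trees.} A \emph{route tree} of depth $h$ and width $M$ is a rooted tree with the following data. Each node $a$ has two \emph{portals} $s_a,t_a\in V$ and a nonempty \emph{region} $X_a\sse V$, and is either \emph{free} or \emph{bound}. It stands for a path from $s_a$ to $t_a$ that is responsible for some vertices of $X_a$. Nodes at depth $h$ are \emph{leaves}, and all others are \emph{internal}. Each internal node has a possibly empty family of \emph{plans}. A plan is a nonempty sequence of at most $M$ distinct children. We require:
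\begin{enumerate}
\item[(R1)] The root is free and both its portals are $r$. Each leaf $\ell$ is free, and has $s_\ell=t_\ell=v$ and $X_\ell=\{v\}$ for some vertex $v=v(\ell)$. We call $\ell$ a \emph{copy} of $v$ and write $\ell\sim v$.
\item[(R2)] The region of a node is contained in the region of its parent. The bound nodes of any one plan have pairwise disjoint regions.
\item[(R3)] The plans of $a$ are the source--sink paths of an explicit acyclic digraph whose inner vertices are the children of $a$.
\end{enumerate}
We write $c\preceq a$ if $c$ equals $a$ or descends from it. For a node $a$ and a plan $\pi=(c_1,\dots,c_j)$ of $a$, let
$$\rad(a)=\max_{v\in X_a\cup\{t_a\}}d(s_a,v),\qquad
\cost(\pi)=d(s_a,s_{c_1})+\sum_{i<j}d(t_{c_i},s_{c_{i+1}})+d(t_{c_j},t_a).$$
A \emph{realization} is obtained by selecting the root and then, for each selected internal node, one plan and the nodes in it. Its cost is the total cost of its plans plus the total radius of its free nodes.

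\begin{theorem}\label{thm:tree}
Fix $\delta>0$. Given $B>0$, one can construct in polynomial time a route tree of depth $h=O(\log n)$ and width $M=O(\log^\delta n)$ with the following property. For every $r$-tour of length at most $B$ there is a realization of cost $O(MB)$ whose leaves are exactly one copy of each vertex of the tour. In time $n^{O(\log n)}$ one can achieve $M=64$. The values $h,M$ do not depend on $B$.
\end{theorem}

A \emph{fractional solution} on a forest of route trees assigns values $x_a\ge0$ to nodes and $x_{a,\pi}\ge0$ to plans so that
\begin{align}
\sum_\pi x_{a,\pi}=x_a,\qquad \sum_{\pi\ni c}x_{a,\pi}&=x_c&&\text{for internal $a$ and children $c$ of $a$,}\label{eq:flow}\\
\sum_{\ell\preceq a,\ \ell\sim v}x_\ell&\le x_a&&\text{for all nodes $a$ and vertices $v$.}\label{eq:once}
\end{align}
Its cost is $\cost(x)=\sum_{a,\pi}x_{a,\pi}\cost(\pi)+\sum_{a\text{ free}}x_a\rad(a)$. By (R3), the values $x_{a,\pi}$ can be represented by a flow with costs on its arcs. So polynomially many variables suffice, and the plans are recovered by path decomposition.

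\begin{theorem}\label{thm:sample}
Let $x$ be a fractional solution on one route tree, with value one at the root. Put $\mu=M+2$ and $\alpha=Mh+1$. In time polynomial in the size of the tree one can sample an $r$-tour $\tau$, jointly distributed with weights $W_\ell\ge0$ on the leaves, such that:
\begin{enumerate}
\item[(a)] $\Ex\,d(\tau)=O(M)\cdot\cost(x)$.
\item[(b)] $\Ex\,W_\ell=x_\ell$ for every leaf $\ell$.
\item[(c)] For every vertex $v$, the sum $\sum_{\ell\sim v}W_\ell$ is at most $\mu$, and it is zero unless $\tau$ visits $v$.
\item[(d)] If $w\ge0$ satisfies $\sum_{\ell\preceq a}w_\ell x_\ell\le x_a$ for all $a$, then $\Ex\big[(\sum_\ell w_\ell W_\ell)^2\big]\le\alpha\sum_\ell w_\ell x_\ell$.
\end{enumerate}
\end{theorem}

These theorems are proved in Sections~\ref{sec:tree} and~\ref{sec:sample}. When rounding, we always delete nodes with $x_a=0$.

\medskip\noindent
{\bf Serving all supported demands.} We say that $x$ \emph{supports} a demand vector $q$ if there are values $z_\ell$ with
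\begin{equation}\label{eq:cap}
0\le z_\ell\le x_\ell\quad\text{for all leaves }\ell,\qquad\qquad
\sum_{\ell\preceq a}q_{v(\ell)}z_\ell\le x_a\quad\text{for all nodes }a,
\end{equation}
and $\sum_{\ell\sim v}z_\ell\ge1$ whenever $q_v>0$. Let $\|x\|$ be the sum of $x_o$ over the roots $o$ of the forest, and set
$$\beta=48\mu\ln(2n)+4\alpha=O(M\log n).$$

\begin{lemma}\label{lem:hall}
Given a fractional solution $x$, one can sample a fixed tour with at most $2\lceil\beta\|x\|\rceil$ $r$-tours and expected length $O(\beta M)\cdot\cost(x)$. With probability at least $9/10$, it can serve every demand vector supported by $x$ without recourse.
\end{lemma}

\begin{proof}
Make $N=\lceil\beta\|x\|\rceil$ independent trials. A trial picks root $o$ with probability $\beta x_o/N$, and does nothing with the remaining probability. If it picks $o$, it applies Theorem~\ref{thm:sample} to $x/x_o$ on the tree of $o$. We output two copies of every sampled $r$-tour. The bound on the length follows from (a).

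For a quantity $Y$ depending on $(\tau,W)$, write $\langle Y\rangle=\sum_ox_o\Ex_o[Y]$, where $\Ex_o$ refers to the sampler at root $o$ and leaves of other trees have weight zero. For $S\sse V$ let $F(S)=\langle\mathbf 1[\tau\text{ meets }S]\rangle$. The number of sampled $r$-tours that meet $S$ is binomial with mean $\beta F(S)$. Consider the event
\begin{quote}
$(*)$ for all $k\ge1$ and all $v_1,\dots,v_k$ with $F(\{v_1,\dots,v_k\})\ge k/(2\mu)$, at least $\beta k/(4\mu)$ sampled $r$-tours meet $\{v_1,\dots,v_k\}$.
\end{quote}
By the Chernoff bound it fails with probability at most $\sum_kn^ke^{-\beta k/(16\mu)}\le\sum_kn^k(2n)^{-3k}<1/10$.

Assume $(*)$, and let $q$ be supported by $x$ through $z$. Decrease $z$ so that $\sum_{\ell\sim v}z_\ell=1$ whenever $q_v>0$. By the max-flow min-cut theorem and (F3), it suffices to show that every nonempty set $A$ of vertices with positive demand is met by at least $q(A)=\sum_{v\in A}q_v$ sampled $r$-tours.

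Put $\xi_v=\sum_{\ell\sim v}(z_\ell/x_\ell)W_\ell$. By (c), $\xi_v\in[0,\mu]$, and $\xi_v=0$ unless $\tau$ visits $v$. By (b), $\langle\xi_v\rangle=1$ for $v\in A$. Let $w_\ell=q_{v(\ell)}z_\ell/x_\ell$ if $v(\ell)\in A$, and $w_\ell=0$ otherwise. By~\eqref{eq:cap} we may apply (d), which gives
$$\Big\langle\Big(\sum_{v\in A}q_v\xi_v\Big)^2\Big\rangle\le\alpha\,q(A).$$
Let $k=\lfloor\mu\,q(A)/\alpha\rfloor+1$. Draw $v_1,\dots,v_k$ from $A$ independently, with probabilities $q_v/q(A)$, and let $S=\{v_1,\dots,v_k\}$. Whether or not there are repetitions,
$$\mathbf 1[\tau\text{ meets }S]\ \ge\ 1-\prod_i\Big(1-\frac{\xi_{v_i}}\mu\Big)\ \ge\ \frac1\mu\sum_i\xi_{v_i}-\frac1{\mu^2}\sum_{i<j}\xi_{v_i}\xi_{v_j}.$$
Averaging over the draws gives
$$\Ex\,F(S)\ \ge\ \frac k\mu-\binom k2\frac{\alpha}{\mu^2q(A)}\ \ge\ \frac k{2\mu}.$$
So $(*)$ applies to some $k$-tuple from $A$. The number of sampled $r$-tours that meet $A$ is therefore at least $\beta k/(4\mu)\ge\beta q(A)/(4\alpha)\ge q(A)$.
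\end{proof}

\noindent
{\bf The linear program.} Build a route tree for each $B=2^jd(r,v)$ with $v\ne r$ and $1\le j\le\lceil\log2n\rceil$. An $r$-tour $\tau$ whose farthest vertex is $v$ has length between $2d(r,v)$ and $2n\,d(r,v)$. Hence one of these values satisfies $d(\tau)\le B\le2d(\tau)$. On this forest we solve:
\begin{align*}
\min\quad&\cost(x)+\lambda\sum_i\nu_i\Big(\sum_ed_ey^i_e+\sum_vq^i_v\,d(r,v)\,u^i_v\Big)\\
\text{s.t.}\quad&x\text{ is a fractional solution with }\|x\|\le n,\\
&z^i\text{ satisfies~\eqref{eq:cap} for }q^i&&\forall i,\\
&u^i_v+\textstyle\sum_{\ell\sim v}z^i_\ell\ge1&&\forall i,\ \forall v\text{ with }q^i_v>0,\\
&y^i(\partial U)\ge u^i_v&&\forall i,\ \forall v\in U\sse V\setminus\{r\},\\
&u,y\ge0.
\end{align*}
The cut constraints are separated by minimum cut computations.

The optimum of this program is $O(M)\cdot\OPT$. To see this, take an optimal solution as in (F4). Realize each of its $r$-tours by Theorem~\ref{thm:tree}, and let $x$ be the sum of the indicator vectors of the realizations. Let $z^i_\ell$ indicate that the $r$-tour serving $v(\ell)$ in scenario $i$ uses the copy $\ell$. Constraints~\eqref{eq:flow}--\eqref{eq:cap} hold for each $r$-tour separately, and so for their sum. Let $u^i$ indicate the vertices served by the recourse tour, and let $y^i$ count its edges. Each of the two inner sums in the objective is then at most the length of that recourse tour.

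\begin{theorem}\label{thm:explicit}
For explicit scenarios there is an algorithm that always returns a feasible solution whose fixed tour has at most $2\lceil2\beta n\rceil$ $r$-tours. With probability at least $3/4$ its cost is $O(M^3\log n)\cdot\OPT$. It runs in time polynomial in the input size and the size of the forest.
\end{theorem}

\begin{proof}
Solve the linear program and apply Lemma~\ref{lem:hall} to $2x$. The fixed tour has expected length $O(\beta M^2)\cdot\OPT=O(M^3\log n)\cdot\OPT$.

In scenario $i$, the restriction of $q^i$ to $\{v:u^i_v\le1/2\}$ is supported by $2x$ through $2z^i$. We assign these demands to the fixed tour by a flow computation and (F3). If this fails, which has probability at most $1/10$ over all scenarios together, we serve everything by recourse. The vector $2y^i$ fractionally connects the other vertices to $r$. By (F1) and (F2), their recourse cost is within a constant factor of the term for scenario $i$ in the objective. Markov's inequality for the length of the fixed tour completes the proof.
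\end{proof}

With $\delta=\eps/3$, or with $M=64$, these are the two ratios of Theorem~\ref{thm:main}.

\section{Algorithm for Black-Box Distributions}\label{sec:blackbox}

\subsection{Choosing the Fixed Tour}

We use sample averages, following Charikar, Chekuri and P\'al~\cite{CCP05}. Since we can afford a constant factor, the argument is short. Let $\mathcal X$ be the set of fixed tours with at most $2\lceil2\beta n\rceil$ $r$-tours. It contains every output of Theorem~\ref{thm:explicit} and an optimal fixed tour $\tau^*$, and $\ln|\mathcal X|$ is polynomial in $n$. Draw $m=\lceil\lambda^2(\ln|\mathcal X|+n)\rceil$ samples from $\D$. Let $\widehat\Ex$ and $\widehat\obj$ refer to their empirical distribution.

\begin{lemma}\label{lem:saa}
With probability at least $1-2e^{-2n}$, every $\tau\in\mathcal X$ satisfies $\obj(\tau)\le2\,\widehat\obj(\tau)+\OPT$.
\end{lemma}

\begin{proof}
The saving $\rec(\emptyset,q)-\rec(\tau,q)$ lies in $[0,\lambda d(\tau)]$, because $\tau$ could be driven in the second stage. By Hoeffding's inequality, its empirical and true means differ by more than $d(\tau)$ with probability at most $2e^{-2m/\lambda^2}$. Take a union bound over $\mathcal X$, and subtract the estimates for $\tau$ and $\tau^*$:
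$$\Ex\,\rec(\tau,q)-\Ex\,\rec(\tau^*,q)\ \le\ \widehat\Ex\,\rec(\tau,q)-\widehat\Ex\,\rec(\tau^*,q)+d(\tau)+d(\tau^*).$$
Hence $\obj(\tau)\le2d(\tau)+\widehat\Ex\,\rec(\tau,q)+\obj(\tau^*)$.
\end{proof}

The mean of $\widehat\obj(\tau^*)$ is $\OPT$, so it is at most $4\,\OPT$ with probability at least $3/4$. Thus, with probability at least $1/2$, Theorem~\ref{thm:explicit} applied to the samples returns a solution of empirical cost $O(M^3\log n)\cdot\OPT$. Repeat $n$ times with fresh samples, and keep the fixed tour $\tau$ whose solution has the least empirical cost. By Lemma~\ref{lem:saa}, $\obj(\tau)=O(M^3\log n)\cdot\OPT$ with probability $1-2^{-\Omega(n)}$.

\subsection{Choosing the Recourse Tour}

For the second stage we use the following result.

\begin{theorem}[{\cite[Section 3.2]{GNS12}}]
Given a fixed tour $\tau$ and demands $q$, one can in polynomial time assign some of the demands to five copies of $\tau$ and serve the others by a recourse tour of cost $O(1)\cdot\rec(\tau,q)$.
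\end{theorem}

Five copies of $\tau$ together with this rule have expected cost $O(1)\cdot\obj(\tau)$. This proves Theorem~\ref{thm:main}, given Theorems~\ref{thm:tree} and~\ref{thm:sample}.

\section{Algorithm for Constructing Route Trees}\label{sec:tree}

In this section we prove Theorem~\ref{thm:tree}. Add $B/n$ to the distance between every two distinct vertices. Costs can only increase, and an $r$-tour of length at most $B$ now has length at most $2B$. For the rest of the section $d$ denotes the modified metric, and $\Ball(v,R)=\{u:d(u,v)\le R\}$.

\subsection{The Construction}

The construction has two integer parameters $b,K\ge2$. Let $h$ be the least integer with $b^h>2n$, and put
$$g=\lceil\log_K\log2n\rceil,\qquad M=8b\,4^g,\qquad\eta=\frac1{6Mh}.$$
For polynomial time take $b=1+\lceil\log^{\delta/2}n\rceil$ and $K=2^{\lceil4/\delta\rceil}$. Then $4^g\le4(\log2n)^{\delta/2}$, so $M=O(\log^\delta n)$. For quasi-polynomial time take $b=2$ and $K=\lceil\log2n\rceil$. Then $g=1$ and $M=64$.

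Each node $a$ has a \emph{budget} $L_a$, and $X_a\cup\{t_a\}\sse\Ball(s_a,L_a)$. The root has budget $2B$ and region $\Ball(r,2B)$. For a node $a$ of depth less than $h$ and for $v\in X_a$, define
$$\rho_a=\eta L_a,\qquad\phi_a(v)=\Big\lfloor\frac{d(s_a,v)}{\rho_a}\Big\rfloor,\qquad\sigma_a(v)=\frac{|X_a|}{|X_a\cap\Ball(v,\rho_a/2)|}.$$
The \emph{class} $\kappa_a(v)\in\{1,\dots,g\}$ is the least $k\ge1$ with $2\sigma_a(v)\le2^{K^k}$. So vertices in dense places have small class. Let $N_{a,k}$ be a maximal subset of $\{v\in X_a:\kappa_a(v)\le k\}$ with pairwise distances greater than $\rho_a$. The balls of radius $\rho_a/2$ around its points are disjoint, so $|N_{a,k}|\le2^{K^k}$. If $\kappa_a(v)\ge k$ then $2\sigma_a(v)\ge2^{K^{k-1}}$. Therefore
\begin{equation}\label{eq:net}
|N_{a,k}|\le(2\sigma_a(v))^K\qquad\text{whenever }\kappa_a(v)\ge k.
\end{equation}

A child $c$ of $a$ is specified by
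\begin{itemize}
\item a position in $\{1,\dots,M\}$ and a class $k\in\{1,\dots,g\}$;
\item positive integer multiples $R_c,L_c$ of $\rho_a$ with $R_c\le L_c\le L_a/b$;
\item portals $s_c,t_c\in N_{a,k}$ with $d(s_c,t_c)\le R_c$;
\item integers $0\le\lo_c\le\hi_c\le1/\eta+1$.
\end{itemize}
Its region consists of the $v\in X_a\cap\Ball(s_c,R_c)$ that have $\kappa_a(v)\ge k$ and, in case $\lo_c<\hi_c$, also have $\lo_c\le\phi_a(v)<\hi_c$. We create all such children with nonempty region. The child is free if $\lo_c=\hi_c$ or if it is a leaf, and bound otherwise. A plan is a sequence $(c_1,\dots,c_j)$ in which $c_i$ has position $i$ and $\hi_{c_i}\le\lo_{c_{i+1}}$ for all $i<j$.

Property (R2) is immediate. Property (R3) holds because the conditions on a plan involve only consecutive nodes. A leaf has budget at most $2B/b^h<B/n$, which is less than the minimum distance. This gives (R1).

\subsection{Size of the Tree}

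Every node has polynomially many children, so the size is $n^{O(\log n)}$ for both choices of parameters.

\begin{lemma}
For the first choice of parameters, the tree has $n^{O(1)}$ nodes, where the exponent depends on $\delta$.
\end{lemma}

\begin{proof}
Fix a vertex $v$ in the region of the root, and consider the subtree of nodes whose region contains $v$. By~\eqref{eq:net}, a node $a$ has at most $D\,\sigma_a(v)^{2K}$ children in this subtree, where $D=4^KMg(1/\eta+2)^4$.

Let $t=\lceil\log_b(4/\eta)\rceil$, and let $a_0,\dots,a_j$ be a maximal path from the root in the subtree. Put $n_i=|X_{a_i}|$ for $i\le j$ and $n_i=1$ for $i>j$. If $i+t\le j$, then $X_{a_{i+t}}$ contains $v$, lies in $X_{a_i}$, and has diameter at most $2b^{-t}L_{a_i}\le\rho_{a_i}/2$. So $\sigma_{a_i}(v)\le n_i/n_{i+t}$, and this is trivially true if $i+t>j$. Hence
$$\prod_{i<j}\sigma_{a_i}(v)\ \le\ n_0n_1\cdots n_{t-1}\ \le\ n^t.$$
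A walk that repeatedly moves to a uniformly random child in the subtree thus follows any given maximal path with probability at least $D^{-h}n^{-2Kt}$. So there are at most $D^hn^{2Kt}$ maximal paths. All regions are nonempty, so the whole tree has at most $n(h+1)D^hn^{2Kt}$ nodes. Both $D$ and $1/\eta$ are polylogarithmic in $n$, and $b\ge\log^{\delta/2}n$. Thus $t=O(1/\delta)$ and $D^h=n^{O(1/\delta)}$ for large $n$.
\end{proof}

\subsection{Splitting a Path}

A \emph{path} $P$ is a sequence of distinct vertices. We write $d(P)$ for its length, and call the distance between its ends its \emph{chord}. A \emph{block} is a contiguous subsequence. Given a partition of $P$ into blocks, the \emph{cut edges} are the edges of $P$ between consecutive blocks. The \emph{gain} of the partition is
$$G=(\text{sum of the chords of the blocks})+(\text{length of the cut edges})-(\text{chord of }P).$$
Fix an internal node $a$, and drop the subscript $a$. A block in $X$ is \emph{anchored} if both its ends have the least class that occurs in the block.

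\begin{lemma}\label{lem:split}
Let $P=(p_1,\dots,p_k)$ be a path in $X$ with $d(P)\le L$. It can be partitioned into at most $M$ anchored blocks, each of length at most $L/(2b)$ and each labeled \emph{forward} or \emph{trapped}, such that:
\begin{enumerate}
\item[(i)] every value of $\phi$ on a forward block is less than every value of $\phi$ on any later forward block;
\item[(ii)] every trapped block has diameter at most $2G+4d(s,p_1)+\rho$, where $G$ is the gain.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f(v)=d(s,v)$ and
$$\Delta=\max_{i\le j}\big[d(p_i,p_j)-f(p_j)+f(p_i)\big],$$
attained at $(i^*,j^*)$. We label a block trapped only if it lies within a subpath from some $u$ to some $w$ with $\phi(w)\le\phi(u)$. Sub-blocks of such a block have the same property. Every vertex $v$ of such a block satisfies
$$d(u,v)+d(v,w)\le2\Delta+f(w)-f(u)\le2\Delta+\rho.$$
Averaging the triangle inequalities through $u$ and through $w$ shows that the block has diameter at most $2\Delta+\rho$.

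We prove two statements by induction on $j$, for a block $I$ in which at most $j$ classes occur:
\begin{enumerate}
\item[(A)] $I$ splits into at most $2^j-1$ anchored blocks.
\item[(B)] $I$ splits into at most $4^j$ anchored blocks, labeled forward or trapped, that satisfy (i).
\end{enumerate}
The case $j=0$ is that of the empty block. Otherwise write $I=I_1JI_2$, where $J$ runs from the first to the last vertex of least class. Then $J$ is anchored, and $I_1,I_2$ have at most $j-1$ classes. This gives (A).

For (B), label $J$ forward. Let $I_1'$ be the longest prefix of $I_1$ on which $\phi<\min_J\phi$. Let $I_2'$ be the longest suffix of $I_2$ on which $\phi>\max_J\phi$. Apply (B) to $I_1'$ and $I_2'$. The rest of $I_1$, if nonempty, may be labeled trapped: take $u$ to be its first vertex and $w$ a minimizer of $\phi$ on $J$. The rest of $I_2$ is symmetric. Apply (A) to these two remainders. Property (i) holds, and the number of blocks is at most $1+2\cdot4^{j-1}+2(2^{j-1}-1)\le4^j$.

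Now group the vertices $p_i$ by the value of $\lfloor2b\,d(p_1,\dots,p_i)/L\rfloor$, and also cut after $p_{i^*}$ and after $p_{j^*}$. This gives at most $2b+3\le4b$ segments, each of length at most $L/(2b)$. In each segment other than the first, find the last vertex, if any, where $\phi$ is at most its maximum over the earlier segments. The prefix ending at that vertex may be labeled trapped, and we apply (A) to it. On the rest of the segment $\phi$ exceeds all its values on earlier segments, and we apply (B). We also apply (B) to the first segment. In total there are at most $4b(2^g+4^g)\le M$ blocks, and (i) holds.

The vertices $p_1,p_{i^*},p_{j^*},p_k$ are ends of blocks, and $f$ is $1$-Lipschitz. Hence
\begin{align*}
G+d(p_1,p_k)&\ge d(p_1,p_{i^*})+d(p_{i^*},p_{j^*})+d(p_{j^*},p_k)\\
&\ge f(p_k)-f(p_1)+\Delta\ \ge\ d(p_1,p_k)-2d(s,p_1)+\Delta.
\end{align*}
So $\Delta\le G+2d(s,p_1)$, which gives (ii).
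\end{proof}

\subsection{Realizing a Tour}

Let $P$ be the given $r$-tour, viewed as a path that starts at $r$. We select nodes from the top down. Each selected node $a$ receives a block $P_a\sse X_a$ of $P$ with $d(P_a)\le L_a$. The root receives $P$.

At a selected internal node $a$, split $P_a$ by Lemma~\ref{lem:split}, and let $G_a$ be the gain. Give the $i$th block $I$ to the following child $c$ of position $i$.
\begin{itemize}
\item Its class $k$ is the least class in $I$. Its portals are points of $N_{a,k}$ within $\rho_a$ of the first and last vertex of $I$. These exist because $I$ is anchored.
\item $L_c$ and $R_c$ are $d(I)+2\rho_a$ and $\mathrm{diam}(I)+2\rho_a$, rounded up to multiples of $\rho_a$. Note that $L_c\le L_a/(2b)+3\eta L_a\le L_a/b$.
\item If $I$ is forward, then $\lo_c=\min_I\phi_a$ and $\hi_c=1+\max_I\phi_a$. If $I$ is trapped, then $\lo_c$ and $\hi_c$ both equal the value $\hi$ of the preceding child, or zero if $i=1$.
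\end{itemize}
Then $I\sse X_c$, and these children form a plan by Lemma~\ref{lem:split}(i). The blocks at each depth partition $P$, and those at depth $h$ are single vertices. So the leaves of the realization are as required.

It remains to bound the cost. Let $\Lambda_j$ be the total budget of the selected nodes at depth $j$. We have $\Lambda_0=2B$ and $\Lambda_{j+1}\le2B+3M\eta\Lambda_j\le2B+\Lambda_j/2$, so $\Lambda_j\le4B$. Summing over selected internal nodes gives $\sum_a\rho_a\le4B\eta h\le B/M$.

Let $e_a$ be the distance from $s_a$ to the first vertex of $P_a$, plus the distance from $t_a$ to its last vertex. At the root $e_a\le2B$, and a selected child $c$ of $a$ has $e_c\le2\rho_a$. So $\sum_ae_a\le4B$.

Each edge of $P$ is a cut edge at exactly one node. In the sum of the gains the chords telescope, and they vanish at the leaves. Hence $\sum_aG_a\le d(P)\le2B$.

The plan of $a$ costs at most the length of its cut edges plus $e_a+\sum_ce_c$, where $c$ ranges over the plan. So all plans together cost at most $10B$. The root has radius at most $2B$, and leaves have radius zero. Every other selected free node $c$ holds a trapped block of its parent $a$, so $\rad(c)\le R_c\le2G_a+4e_a+4\rho_a$. These radii sum to at most $M\sum_a(2G_a+4e_a+4\rho_a)=O(MB)$. This proves Theorem~\ref{thm:tree}.

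\section{Algorithm for Sampling a Tour}\label{sec:sample}

In this section we prove Theorem~\ref{thm:sample}. The natural sampler chooses plans independently from the top down and lets $W$ indicate the selected leaves. It need not satisfy (c): a vertex might be reached only rarely, but then through many copies. We therefore connect a vertex as soon as the conditional expected number of its copies reaches one. The free nodes above those copies pay for the connection. They are then sampled independently of their ancestors, which ensures that none of them pays twice. Their radii pay for attaching them.

\subsection{The Sampler}

To \emph{expand} an internal node $a$ is to select a plan $\pi$, and the nodes in it, with probability $x_{a,\pi}/x_a$. To \emph{grow} a free internal node $a$ is to expand it and then to expand selected bound nodes, one at a time, until none is left. The selected free nodes are the \emph{outputs}. A free node $c$ whose lowest free proper ancestor is $a$ is an output with probability $x_c/x_a$. By (R2) and induction,
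\begin{equation}\label{eq:disjoint}
\text{the nodes awaiting expansion during one growth have pairwise disjoint regions.}
\end{equation}

A growth defines a walk. Start with the edge $s_at_a$. Whenever a node $c$ is expanded with plan $(c_1,\dots,c_j)$, replace its edge $s_ct_c$ by $s_c,s_{c_1},t_{c_1},\dots,s_{c_j},t_{c_j},t_c$. Let $\len(a)$ be the expected length of the final walk, and put $\len(\ell)=0$ for leaves. The walk consists of the edges counted in the costs of its plans and one edge $s_ct_c$ for each output. Therefore
\begin{equation}\label{eq:len}
\sum_{a\text{ free}}x_a\len(a)\le\cost(x).
\end{equation}
Finally, let $m_v(c)=\sum_{\ell\preceq c,\,\ell\sim v}x_\ell/x_c$. By~\eqref{eq:once} it is at most one, and it is zero unless $v\in X_c$.

\begin{algorithm}[h]
\caption{Sampling an $r$-tour from a route tree}\label{alg:sample}
\begin{algorithmic}[1]
\STATE Let $T$ be the graph with the single vertex $r$, and let $\cP=\{\text{root}\}$.
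\WHILE{$\cP\ne\emptyset$}
\STATE Set $p_c=x_c/x_a$ if $c\preceq a$ for some $a\in\cP$, and $p_c=0$ otherwise.
\STATE Let $H=\{v:\sum_{\ell\sim v}p_\ell\ge1\}$.
\STATE Let $\cR=\cP\cup\{a\text{ free}:p_a>0,\ X_a\cap H\ne\emptyset\}$.
\STATE\label{step:mst} Connect $H$ to $T$ by a minimum spanning tree in the metric with $T$ contracted.
\FOR{each internal node $a\in\cR$ in turn}
\STATE\label{step:grow} With probability $p_a$, join $s_a$ to its nearest vertex of $T$, grow $a$, and add the walk to $T$.
\ENDFOR
\STATE Replace $\cP$ by the set of outputs that are not in $\cR$.
\ENDWHILE
\STATE {\bf output} the $r$-tour obtained by doubling $T$ and shortcutting.
\end{algorithmic}
\end{algorithm}

An iteration of the while loop in Algorithm~\ref{alg:sample} is a \emph{phase}. The nodes of $\cR$ are \emph{released} in that phase. We write $p'$ for the values of $p$ defined by the new set $\cP$; after the last phase $p'=0$. The multigraph $T$ is always connected and contains $s_a$ for every $a\in\cP$.

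\begin{claim}\label{cl:phase}
No node of $\cP$ is a proper ancestor of another. There are at most $h+1$ phases, and each node is released at most once. Conditioned on the start of a phase, $\Ex\,p'_c=p_c$ for every free node $c\notin\cR$.
\end{claim}

\begin{proof}
The new nodes of $\cP$ lie strictly below the old ones. This bounds the number of phases, and shows that a value $p_c=0$ stays zero.

Let $c$ be free with $p_c>0$. Consider the free nodes on the path down to $c$ from its ancestor in $\cP$. Since regions are nested, the released ones form a nonempty initial segment. If $c$ is released, then no node of the path enters the new $\cP$. So $p'_c=0$, and $c$ is never released again.

Otherwise let $a$ be the last released node on the path, which we call the \emph{sponsor} of $c$, and let $c'$ be the next free node. Then $c'$ is the only node of the path that can enter the new $\cP$, which proves the first assertion. It enters with probability $p_ax_{c'}/x_a$. In that case $p'_c=x_c/x_{c'}$, and otherwise $p'_c=0$. So $\Ex\,p'_c=p_ax_c/x_a=p_c$.
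\end{proof}

\subsection{Expected Length}

\begin{lemma}\label{lem:mst}
Step~\ref{step:mst} adds length at most $2M\sum_{a\in\cR}p_a\len(a)$.
\end{lemma}

\begin{proof}
Let $y_e$ be the sum, over internal $a\in\cR$, of $p_a$ times the expected number of occurrences of $e$ in the walk of $a$. Then $\sum_ed_ey_e=\sum_{a\in\cR}p_a\len(a)$. By (F1) it suffices to show that $y(\partial U)\ge1/M$ whenever $U$ is disjoint from $T$ and contains some $v\in H$.

For an internal $a\in\cR$ with $s_a\notin U$, call an output $c$ of $a$ \emph{entering} if $s_c\in U$ and $v\in X_c$. Let $Z_a$ be the sum of $m_v(c)$ over the entering outputs in a growth of $a$. Consider a copy $\ell$ of $v$ with $p_\ell>0$. All free nodes on the path from $\cP$ to $\ell$ are released. The first has its portal $s$ outside $U$, and the last has $s_\ell=v\in U$. So two consecutive ones $a,c$ have $s_a\notin U$ and $s_c\in U$. The copies of $v$ below $c$ have total $p$-value $p_a(x_c/x_a)m_v(c)$. Hence
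$$1\le\sum_{\ell\sim v}p_\ell\le\sum_{a}p_a\,\Ex Z_a,$$
where $a$ ranges over the internal nodes of $\cR$ with $s_a\notin U$.

Condition on the growth of $a$ up to and including the first expansion that selects an entering output, if there is one. Let $\pi$ be the plan selected there. The expanded node has $v$ in its region. By~\eqref{eq:disjoint}, every entering output is therefore in $\pi$ or below a bound node of $\pi$. The outputs below a bound node $c\in\pi$ have expected total $m_v$-value $m_v(c)$. So the conditional mean of $Z_a$ is at most $\sum_{c\in\pi}m_v(c)\le M$. A walk with an entering output crosses $\partial U$, so
$$\Ex Z_a\le M\cdot\Pr[\text{the walk of $a$ crosses }\partial U].$$
The two displays give $1\le M\,y(\partial U)$.
\end{proof}

In Step~\ref{step:grow}, the distance from $s_a$ to $T$ is at most $\rad(a)$, because either $a\in\cP$ or $X_a$ meets $H$. So the conditional expected length added in a phase is at most
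$$\sum_{a\in\cR}p_a\big((2M+1)\len(a)+\rad(a)\big).$$
By Claim~\ref{cl:phase}, the value $p_a$ of a free node, stopped when $a$ is released, is a nonnegative martingale that starts at $x_a$. So the expected length of the final $T$ is at most $\sum_{a\text{ free}}x_a((2M+1)\len(a)+\rad(a))$. Together with~\eqref{eq:len}, this proves (a).

\subsection{The Weights}

The weights are needed only in the analysis. Divide the run into \emph{moves}. A move is either the coin toss for a released node together with the expansion of that node if the toss succeeds, or the expansion of one bound node. The node at which the next move is made is determined by the past. Each internal node has at most one move in the entire run.

The vertices in the first set $H$ are \emph{frozen} from the start. Any other vertex $v$ becomes frozen after the first move at which the outputs $c\notin\cR$ produced so far in the current phase satisfy $\sum_cm_v(c)\ge1$. It then belongs to $H$ in the next phase. Conversely, a vertex that is not frozen at the start of a phase is not in $H$, and none of its copies is released in that phase.

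Initially $W_\ell=x_\ell$. After each move, up to and including the one that freezes $v(\ell)$, set $W_\ell$ to the conditional expectation of $p'_\ell$ given the moves so far. Once $v(\ell)$ is frozen, $W_\ell$ does not change. By Claim~\ref{cl:phase}, $W_\ell$ is a martingale over the whole run, and the number of moves is bounded. This proves (b).

The effect of a move at a node $a$ can be read off from the proof of Claim~\ref{cl:phase}. Call a leaf $\ell\preceq a$ \emph{affected} if $v(\ell)$ is not yet frozen and the sponsor of $\ell$ is the released node currently being processed. Only affected leaves change their weight. After the move, an affected leaf has
\begin{equation}\label{eq:move}
W_\ell=\begin{cases}x_\ell/x_c&\text{if $\ell\preceq c$ for a node $c$ selected in this move,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{proof}[Proof of (c)]
If $v$ is never frozen, then its copies end with weight zero. If it is frozen, then it lies in some set $H$ and is visited. If it is frozen from the start, its total weight is at most one by~\eqref{eq:once}.

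Otherwise consider the move that freezes $v$. The node expanded in this move has $v$ in its region, so by~\eqref{eq:disjoint} no other node that was awaiting expansion does. Each copy of $v$ with positive weight is therefore of one of three kinds.
\begin{itemize}
\item It lies at or below an earlier output $c\notin\cR$ of this phase. These copies have total weight less than one, since $v$ was not yet frozen.
\item It is affected by this move. By~\eqref{eq:move}, these copies have total weight at most $\sum_cm_v(c)\le M$, where $c$ ranges over the selected plan.
\item Its sponsor has not been processed yet. These copies still have $W_\ell=p_\ell$, so their total weight is less than one, since $v\notin H$.
\end{itemize}
The sum is at most $M+2$.
\end{proof}

\begin{proof}[Proof of (d)]
The process $Y=\sum_\ell w_\ell W_\ell$ is a martingale that starts at $Y_0=\sum_\ell w_\ell x_\ell\le1$. Consider a move at $a$. Let $S$ and $S'$ be the contributions of the affected leaves to $Y$ before and after it. By~\eqref{eq:move} and the hypothesis on $w$, we have $0\le S'\le M$. The conditional mean of $S'$ is $S$, so the conditional variance of the move is at most $MS$.

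Now $S$ is at most the value of the nonnegative martingale $\sum_{\ell\preceq a}w_\ell W_\ell$ just before the move. By optional stopping, the move at $a$ contributes at most $M\sum_{\ell\preceq a}w_\ell x_\ell$ to the variance of the final $Y$. Each leaf has $h$ proper ancestors. Hence $\Ex\,Y^2\le Y_0^2+MhY_0\le\alpha Y_0$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:sample} and~\ref{thm:main}.

\section{Hardness of Approximation}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. We start from the gap version of $3$-coloring.

\begin{theorem}[\cite{P94}]
There is $\gamma_0>0$ for which it is NP-hard to distinguish $3$-colorable graphs (YES case) from graphs in which every $3$-coloring leaves at least a $\gamma_0$ fraction of the edges monochromatic (NO case).
\end{theorem}

\subsection{The Reduction}

Take such a graph, with no isolated vertices. Let $U$ be the set of pairs $(v,j)$ and $(f,j)$, where $v$ is a vertex, $f$ is an edge and $j\in\mathbb Z_3$. For each edge $f=vv'$ form five triples: $\{v\}\times\mathbb Z_3$, $\{v'\}\times\mathbb Z_3$, and $\{(v,j),(v',j),(f,j)\}$ for each $j$. Let $e$ be a uniformly random member of this multiset of triples, and let $\gamma=\gamma_0/5$.

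\begin{claim}\label{cl:triples}
In the YES case, $U$ has a $3$-coloring in which every triple has all three colors. In the NO case, $\Pr[\,|A\cap e|\ne1\,]\ge\gamma$ for every $A\sse U$.
\end{claim}

\begin{proof}
Given a proper coloring $\chi$ with values in $\mathbb Z_3$, let $\chi(f)$ be the color missing from the ends of $f$. Give $(v,j)$ the color $\chi(v)+j$, and $(f,j)$ the color $\chi(f)+j$. This proves the first part.

Given $A$, color $v$ with $j$ if $(v,j)$ is the only point of $A$ in $\{v\}\times\mathbb Z_3$, and arbitrarily if there is no such $j$. An edge whose five triples each meet $A$ exactly once is then properly colored. This proves the second part.
\end{proof}

Fix a depth $h\ge1$. The \svrp{} instance is as follows.

\medskip\noindent
\emph{Metric.} Let $p(u)=\Pr[u\in e]$ for $u\in U$, and $p(w)=\prod_ip(w_i)$ for a word $w$ over $U$. The words of length at most $h$ form a tree. The edge above a nonempty word $w$ has length $p(w)$. The depot is joined to the empty word by an edge of length $h$. Thus $|U|^h\le n\le|U|^{h+1}$.

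\medskip\noindent
\emph{Demand distribution.} Build a random ternary subtree, starting from the empty word. Each of its nodes $w$ with $|w|<h$ draws an independent triple $e$ and includes the children $wu$ for $u\in e$. The $3^h$ leaves of the subtree have demand one, and all other vertices have demand zero.

\medskip\noindent
\emph{Inflation.} We set $\lambda=h$.

\subsection{Analysis}

\emph{YES case.} For each of the $3^h$ sequences of $h$ colors, take one $r$-tour through all leaves with that color sequence. Each color class of $U$ has total $p$-value one. So the subtree spanned by these leaves has length one on each of its $h$ levels, and the $r$-tour has length $4h$. Every scenario has exactly one leaf with each color sequence, so no recourse is needed. Hence $\OPT\le4h\,3^h$.

\medskip\noindent
\emph{NO case.} We first prove an inequality for a single level.

\begin{claim}\label{cl:level}
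For $t\in\mathbb R_{\ge0}^U$, let $S=\Ex\sum_{u\in e}t_u$ and $C=\Ex\sum_{\{u,u'\}\sse e}t_ut_{u'}$, the latter sum being over the three pairs in $e$. Then $\Ex\sum_{u\in e}t_u^2+3C\ge(1+\gamma/16)S^2$.
\end{claim}

\begin{proof}
By scaling assume $S=1$. Then the left side equals $1+\Ex[(\sum_{u\in e}t_u-1)^2]+C$. Let $A=\{u:t_u\ge1/4\}$. If $e$ misses $A$, the square is at least $1/16$. If $|A\cap e|\ge2$, the sum over pairs is at least $1/16$. Now apply Claim~\ref{cl:triples}.
\end{proof}

\begin{lemma}\label{lem:hit}
Let $\theta=\gamma/500$. Any $r$-tour $\tau$ visits a vertex of positive demand with probability at most $d(\tau)/(\theta h^2)$.
\end{lemma}

\begin{proof}
Let $P_w$ be the probability that $\tau$ visits a demand at or below $w$, given that $w$ is in the random subtree. We may assume $P_\emptyset>0$. For $|w|<h$, define $S$ and $C$ as in Claim~\ref{cl:level} with $t_u=P_{wu}$. The product of three numbers in $[0,1]$ is at most the average of their pairwise products. So
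$$P_w=\Ex\Big[1-\prod_{u\in e}(1-P_{wu})\Big]\le S-\tfrac23C.$$
With $\psi(t)=t^2+\frac92t$, Claim~\ref{cl:level} now gives
\begin{equation}\label{eq:psi}
\sum_up(u)\,\psi(P_{wu})\ \ge\ \Big(1+\frac\gamma{16}\Big)S^2+\frac92\Big(S-\frac23C\Big)\ \ge\ \psi(P_w)+\frac\gamma{16}P_w^2.
\end{equation}
Let $\Phi_j=\sum_{|w|=j}p(w)\psi(P_w)$, and let $a_j$ be the sum of $p(w)$ over words of length $j$ with $P_w>0$. Both are positive. On $[0,1]$ we have $\psi(t)\le\frac{11}2t$. So $\Phi_j\le\frac{11}2a_j$, and by Cauchy--Schwarz $\sum_{|w|=j}p(w)P_w^2\ge(\frac2{11}\Phi_j)^2/a_j$. Summing~\eqref{eq:psi} with weights $p(w)$ gives $\Phi_{j+1}\ge\Phi_j(1+\theta\Phi_j/a_j)$. Since $\theta\Phi_j/a_j\le1$, it follows that
$$\frac1{\Phi_j}-\frac1{\Phi_{j+1}}\ \ge\ \frac\theta{2a_j}.$$
The tour crosses the edge above every $w$ with $P_w>0$ at least twice, and $a_0=1\le h$. So $d(\tau)\ge2\sum_{j<h}a_j$. Therefore
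$$\frac1{P_\emptyset}\ \ge\ \frac1{\Phi_0}\ \ge\ \frac\theta2\sum_{j<h}\frac1{a_j}\ \ge\ \frac{\theta h^2}{2\sum_{j<h}a_j}\ \ge\ \frac{\theta h^2}{d(\tau)},$$
as claimed.
\end{proof}

An $r$-tour serves at most one demand. So a fixed tour that serves $F$ demands in expectation has length at least $\theta h^2F$. Every other demand needs its own recourse trip, at cost at least $2h\lambda=2h^2$. Hence $\OPT\ge\theta h^2\,3^h$, and the gap between the two cases is at least $\theta h/4$.

\medskip\noindent
\emph{Listing the scenarios.} A scenario is determined by $(3^h-1)/2$ triples. For constant $h$ we list all the choices. For larger $h$ we list $nh^2$ independent samples, which leaves the YES case intact. By Hoeffding's inequality, with probability at least $1-2^ne^{-2n}$, no vertex set has an empirical probability of containing a demand that exceeds the true one by more than $1/h$. An $r$-tour that visits a leaf has length at least $2h$. So Lemma~\ref{lem:hit} remains true with $\theta/2$ in place of $\theta$, and the gap is at least $\theta h/8$.

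\medskip\noindent
{\bf Hardness Factor.} Let $N=|U|$, so that $\log n=\Theta(h\log N)$. Taking $h$ constant proves (i).

For (ii), take $h=\lceil\log^{2/\eps}N\rceil$. Then $n$ is quasi-polynomial in $N$, and $h=\omega(\log^{1-\eps}n)$.

For (iii), take $h=\lceil N^\zeta\rceil$ for a constant $\zeta>0$. Then $h=\Omega(\zeta\log n/\log\log n)$. An algorithm with ratio $o(\log n/\log\log n)$ and running time $2^{(\log n)^{O(1)}}$ would distinguish the two cases in time $2^{N^{O(\zeta)}}$, and $\zeta$ is arbitrary. This proves Theorem~\ref{thm:hard}.

\section{Group Steiner Tree}\label{sec:gst}

We end with the proof of Theorem~\ref{thm:gst}. We are given groups $G_1,\dots,G_k\sse V$ and seek a shortest tree that meets all of them. Pass to the shortest-path metric, and guess a vertex $r$ of an optimal tree. Doubling that tree gives an $r$-tour that meets every group and has at most twice the optimal length.

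For each route tree built in Section~\ref{sec:explicit}, minimize $\cost(x)$ over fractional solutions with root value one and values $z^i_\ell$ that satisfy, for each group $i$,
$$0\le z^i_\ell\le x_\ell,\qquad z^i_\ell=0\ \text{ if }v(\ell)\notin G_i,\qquad\sum_\ell z^i_\ell=1,\qquad\sum_{\ell\preceq a}z^i_\ell\le x_a\ \text{ for all }a.$$
Keep the cheapest feasible solution. By Theorem~\ref{thm:tree}, its cost is $O(M)$ times the optimum: realize the doubled tree and mark one leaf for each group.

Sample an $r$-tour by Theorem~\ref{thm:sample}, and let $Y_i=\sum_\ell(z^i_\ell/x_\ell)W_\ell$. By (b) and (d), $\Ex\,Y_i=1$ and $\Ex\,Y_i^2\le\alpha$. So $Y_i>0$ with probability at least $1/\alpha$, and in that case the tour meets $G_i$ by (c). The union of $\lceil\alpha\ln(10k)\rceil$ independent samples is connected and meets all groups with probability at least $9/10$. By (a), its expected length is $O(M^3\log n\cdot\log k)$ times the optimum. Taking $\delta=\eps/3$ proves the theorem.

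\begin{thebibliography}{99}

\bibitem{AG87}
K.~Altinkemer and B.~Gavish.
Heuristics for unequal weight delivery problems with a fixed error guarantee.
\emph{Oper. Res. Lett.}, 6:149--158, 1987.

\bibitem{A98}
S.~Arora.
Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems.
\emph{J. ACM}, 45(5), 1998.

\bibitem{BM04}
Y.~Bartal and M.~Mendel.
Multi-embedding of metric spaces.
arXiv:cs/0408003, 2004.

\bibitem{BCK07}
A.~Blum, S.~Chawla, D.~Karger, T.~Lane, A.~Meyerson, and M.~Minkoff.
Approximation algorithms for orienteering and discounted-reward TSP.
\emph{SIAM J. Comput.}, 37(2), 2007.

\bibitem{CCP05}
M.~Charikar, C.~Chekuri, and M.~P\'al.
Sampling bounds for stochastic optimization.
In \emph{APPROX-RANDOM}, 2005.

\bibitem{CP05}
C.~Chekuri and M.~P\'al.
A recursive greedy algorithm for walks in directed graphs.
In \emph{FOCS}, 2005.

\bibitem{FRT04}
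J.~Fakcharoenphol, S.~Rao, and K.~Talwar.
A tight bound on approximating arbitrary metrics by tree metrics.
\emph{J. Comput. Syst. Sci.}, 69(3):485--497, 2004.

\bibitem{GKR00}
N.~Garg, G.~Konjevod, and R.~Ravi.
A polylogarithmic approximation algorithm for the group Steiner tree problem.
\emph{J. Algorithms}, 37(1):66--84, 2000.

\bibitem{GB93}
M.~Goemans and D.~Bertsimas.
Survivable networks, linear programming relaxations and the parsimonious property.
\emph{Math. Program.}, 60, 1993.

\bibitem{GNS12}
I.~L. G{\o}rtz, V.~Nagarajan, and R.~Saket.
Stochastic vehicle routing with recourse.
arXiv:1202.5797, 2012.

\bibitem{GLL19}
F.~Grandoni, B.~Laekhanukit, and S.~Li.
$O(\log^2k/\log\log k)$-approximation algorithm for directed Steiner tree: a tight quasi-polynomial-time algorithm.
In \emph{STOC}, 2019.

\bibitem{GNR12}
A.~Gupta, V.~Nagarajan, and R.~Ravi.
Approximation algorithms for VRP with stochastic demands.
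\emph{Oper. Res.}, 60(1), 2012.

\bibitem{GS06}
A.~Gupta and A.~Srinivasan.
An improved approximation ratio for the covering Steiner problem.
\emph{Theory of Computing}, 2(1):53--64, 2006.

\bibitem{HR85}
M.~Haimovich and A.~H.~G. Rinnooy Kan.
Bounds and heuristics for capacitated routing problems.
\emph{Math. Oper. Res.}, 10(4):527--542, 1985.

\bibitem{HKKSW07}
E.~Halperin, G.~Kortsarz, R.~Krauthgamer, A.~Srinivasan, and N.~Wang.
Integrality ratio for group Steiner trees and directed Steiner trees.
\emph{SIAM J. Comput.}, 36(5), 2007.

\bibitem{HK03}
E.~Halperin and R.~Krauthgamer.
Polylogarithmic inapproximability.
In \emph{STOC}, 2003.

\bibitem{KRS02}
G.~Konjevod, R.~Ravi, and A.~Srinivasan.
Approximation algorithms for the covering Steiner problem.
\emph{Random Struct. Algorithms}, 20(3):465--482, 2002.

\bibitem{LST90}
J.~K. Lenstra, D.~B. Shmoys, and \'E.~Tardos.
Approximation algorithms for scheduling unrelated parallel machines.
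\emph{Math. Program.}, 46:259--271, 1990.

\bibitem{P94}
E.~Petrank.
The hardness of approximation: gap location.
\emph{Computational Complexity}, 4, 1994.

\bibitem{R26}
L.~Rohwedder.
Approximating submodular orienteering via rooted subgraph decomposition.
arXiv:2611.03212, 2026.

\bibitem{RZ26}
L.~Rohwedder and R.~Zenklusen.
Strong and compact policies for submodular Markov decision processes via LP-based submodular orienteering.
arXiv:2609.15539, 2026.

\bibitem{ZX26}
J.~Zhao and M.~Xiao.
Tight approximations for fixed-order vehicle routing with stochastic demands.
arXiv:2610.16802, 2026.

\end{thebibliography}

\end{document}
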